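# Transport noise prevents implosion in the three-dimensional compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smooth solutions of the barotropic compressible Navier–Stokes equations on $\mathbb T^3$ can implode in finite time. We prove that a fixed, energy-preserving transport noise, made of 28 explicit trigonometric vector fields, prevents this. For arbitrarily large data without vacuum and large noise intensity $A$, the strong solution is global and converges exponentially to equilibrium with probability at least $1-CA^{-1/100}$. The result covers all physical viscosities and all smooth pressure laws with $p'>0$. The constants depend on the data only through pointwise bounds. As a consequence we obtain large-data solutions with a noise-driven free interface that never self-intersects.

## 1. Introduction

On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ consider

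$$
\begin{aligned}
d\rho+\operatorname{div}(\rho u)\,dt&=-\sqrt A\sum_\alpha \operatorname{div}(\rho\sigma_\alpha)\circ dW^\alpha,\\
d(\rho u)+\big[\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)-Lu\big]dt&=-\sqrt A\sum_\alpha\operatorname{div}(\rho u\otimes\sigma_\alpha)\circ dW^\alpha .
\end{aligned}\tag{1.1}
$$

Here $L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, the $\sigma_\alpha$ are divergence free, and the $W^\alpha$ are independent Brownian motions. We assume

$$\mu>0,\qquad \mu+\lambda\ge0,\qquad p\in C^\infty(0,\infty),\qquad p'>0 .$$

This includes the physical range $2\mu+3\lambda\geq 0$. Fluid particles move according to

$$dX_t=u(t,X_t)\,dt+\sqrt A\sum_\alpha\sigma_\alpha(X_t)\circ dW^\alpha_t. \tag{1.2}$$

The noise does not change the energy identity.

### Known results

For (1.1), weak solutions were constructed by Breit, Feireisl and Hofmanová with Zatorska [6] and with Mucha [5]. Del Sarto, Hieber and Zöchling [13] proved local strong well-posedness for the version with a free boundary moved by (1.2). None of these results excludes singularities.

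Without noise, global regularity is known under smallness conditions [23, 18]. It is false for large data. Merle, Raphaël, Rodnianski and Szeftel [24] constructed solutions whose density becomes infinite in finite time; see also [8]. Cao-Labora, Gómez-Serrano, Shi and Staffilani [10] did so on $\mathbb T^3$, from smooth data with positive density, for instance with $L=\Delta$ and $p=\frac57\rho^{7/5}$.

For *incompressible* fluids, Flandoli and Luo [15] showed that transport noise in the vorticity equation prevents blow-up with high probability. Agresti [1] recently proved this for transport noise in the velocity equation. Breit and Mensah [7] used strong transport noise to delay self-contact in two-dimensional fluid–structure interaction. These works move the noise to high frequencies, chosen according to the data, and pass to a deterministic limit with enhanced viscosity.

The compressible problem has a different obstruction. The density does not diffuse, so mixing makes it converge only weakly. Weak convergence controls neither the pressure nor $\sup\rho$, which is the quantity that blows up. To our knowledge, no large-data global regularity result for (1.1) was known.

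### Results

Fix a finite set $\mathcal K\subset\mathbb Z^3\setminus\{0\}$ and weights $c_k>0$ such that

$$\sum_{k\in\mathcal K}c_k(k\cdot\xi)^4=3|\xi|^4\qquad(\xi\in\mathbb R^3).\tag{1.3}$$

Let $e_{k,1},e_{k,2}$ be an orthonormal basis of $k^\perp$. The fields $\sigma_\alpha$ are

$$\sqrt{c_k}\,|k|\,e_{k,i}\cos(k\cdot x),\qquad \sqrt{c_k}\,|k|\,e_{k,i}\sin(k\cdot x),\qquad k\in\mathcal K,\ i=1,2 .$$

For example, take the three coordinate vectors with weight $2$ and the four vectors $(1,\pm1,\pm1)$ with weight $1/4$. This gives 28 fields.

Write $\langle g\rangle$ for the spatial mean, and put

$$\nu=2\mu+\lambda,\qquad \bar\rho=\langle\rho_0\rangle,\qquad \bar u=\langle\rho_0u_0\rangle/\bar\rho,\qquad \delta=\tfrac1{100}.$$

The effective viscous flux is $F=\nu\operatorname{div}u-p(\rho)+\langle p(\rho)\rangle$. Strong solutions are defined in Section 2.

**Theorem 1.** *Let $M\ge1$. There are $A_0,C,c>0$, depending only on $M,\mu,\lambda,p$ and the fields $\sigma_\alpha$, with the following property. Let $A\ge A_0$, and let $\rho_0\in W^{1,6}$ and $u_0\in W^{5/3,6}$ satisfy*

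$$M^{-1}\le\rho_0\le M,\qquad |u_0|\le M. \tag{1.4}$$

*Then, with probability at least $1-CA^{-\delta}$, the unique maximal strong solution of (1.1) exists for all $t\geq0$ and satisfies:*

1. $e^{-CA^{-\delta}}\inf\rho_0\le\rho(t,x)\le e^{CA^{-\delta}}\sup\rho_0$ *and* $\|\rho(t)-\bar\rho\|_\infty\le Ce^{-ct}$ *for all $t\ge 0$;*
2. $\|u(t)-\bar u\|_\infty\le CA^{-1}e^{-ct}$ *for all* $t\ge CA^{-1}\log A$;
3. $\int_0^\infty\|F(t)\|_\infty\,dt\le CA^{-\delta}$.

In particular, the theorem applies to the imploding data of [10]. Only the intensity of the noise depends on the data. Since no derivative of the data enters the constants, we can also treat discontinuous densities.

**Theorem 2 (free interfaces).** *Let $A\ge A_0$, and let $\rho_0,u_0$ be measurable and satisfy (1.4). With probability at least $1-CA^{-\delta}$, the pathwise form (2.2) of the system has a global distributional solution with $u\in L^\infty_{t,x}\cap L^2_{\rm loc}H^1$ that satisfies assertions 1 and 2. For this solution, (1.2) has a pathwise flow of homeomorphisms $X_t$.*

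*Suppose also that $\rho_0$ is continuous up to the boundary on each side of a closed embedded surface $\Gamma_0=\partial\Omega_0$. Then $\Gamma_t=X_t(\Gamma_0)$ is topologically embedded for all $t$, and $\rho(t)$ is continuous up to $\Gamma_t$ on each side. For $y\in\Gamma_0$ the jump satisfies*

$$e^{-Ct}\big|[\log\rho_0](y)\big|\le\big|[\log\rho](t,X_t(y))\big|\le e^{-ct}\big|[\log\rho_0](y)\big| .$$

The interface obeys the kinematic condition of [13], and the distributional equations contain the balance of normal stresses. There is fluid on both sides: we do not treat the one-phase problem of [13] or its additional Itô forcing. We do not claim uniqueness or adaptedness in Theorem 2. For deterministic small-energy solutions with density jumps, see [17].

### The proof

Along particle paths, $\nu\frac d{dt}\log\rho=\langle p\rangle-p-F$. So assertion 3 is the heart of the matter. It follows from three estimates.

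* **Mixing of the pressure (Section 3).** We estimate a finite hierarchy of nonlinear functions of $\rho$ in $H^{-1}$, together with the momentum. Each level gains a power of $A$. After a time $O(A^{-1}\log A)$, the velocity is within $O(A^{-40})$ of $\bar u$ in $L^2$, although $\rho$ may still oscillate with amplitude of order one.
* **Non-concentration of kinetic energy (Section 4).** During that initial layer, the energy bound is too weak. We control a singular two-point interaction of the kinetic energy density. The noise separates nearby points fast enough to absorb the viscous energy flux.
* **A Schauder estimate with rough density (Section 5).** It turns both integral bounds into pointwise bounds. It uses the continuity equation but no modulus of continuity of $\rho$.

We use several known ideas. The effective flux and effective velocity come from [16, 22, 26]. Mean-square decay of negative Sobolev norms under random flows was established in [11, 4]. Singular Lyapunov functions for the two-point motion go back to [3]. The compactness approach to Schauder estimates is due to [2, 9], and a stochastic version is central in [1].

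## 2. Preliminaries

Constants, including those in $\lesssim$, depend only on the quantities listed in Theorem 1, unless we say otherwise. The intensity $A$ is taken large in terms of these quantities. We write $p$ for $p(\rho)$ and $T_\alpha=\sigma_\alpha\cdot\nabla$.

### Strong solutions

Let $\psi_t$ be the flow of $d\psi=\sqrt A\sum\sigma_\alpha(\psi)\circ dW^\alpha$. It consists of smooth volume-preserving diffeomorphisms [21]. Put $\tilde g=g\circ\psi_t$ and $\mathsf Dg=(\partial_t\tilde g)\circ\psi_t^{-1}$. By the Itô–Wentzell formula, (1.1) is the system

$$\mathsf D\rho=-\operatorname{div}(\rho u),\qquad \rho(\mathsf Du+u\cdot\nabla u)=Lu-\nabla p. \tag{2.1}$$

Let $Z=(D\psi_t)^{-1}$ and $b=Z\tilde u$. Piola's identity $\partial_kZ_{ki}=0$ gives $\operatorname{div}b=(\operatorname{div}u)\circ\psi_t$ and turns (2.1) into

$$\partial_t\tilde\rho+\operatorname{div}(\tilde\rho b)=0,\qquad \tilde\rho(\partial_t+b\cdot\nabla)\tilde u=\operatorname{div}(a\nabla\tilde u-\tilde pZ^{\mathsf T}). \tag{2.2}$$

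Here $(a\nabla w)_{ik}=a^{kl}_{ij}\partial_lw_j$, with

$$a^{kl}_{ij}=\mu\delta_{ij}Z_{km}Z_{lm}+(\mu+\lambda)Z_{ki}Z_{lj}.$$

For $Z=I$ we call this tensor $a_0$. Thus $\operatorname{div}(a_0\nabla w)=Lw$ and $a_0\xi:\xi\ge\mu|\xi|^2$. The pathwise meaning of (1.2) is $X_t=\psi_t(Y_t)$ with $\dot Y=b(t,Y)$.

A *strong solution* is an adapted solution of (2.2) such that, on each compact interval $[0,T]$ of existence,

$$0<\tilde\rho\in C([0,T];W^{1,6}),\qquad \tilde u\in\mathcal E_T:=W^{1,6}(0,T;L^6)\cap L^6(0,T;W^{2,6}).$$

We have $\mathcal E_T\subset C([0,T];W^{5/3,6})\subset C([0,T];C^1)$, and we include $\sup_t\|\cdot\|_{W^{5/3,6}}$ in the norm of $\mathcal E_T$.

We use the following form of parabolic maximal regularity [14]. Let $B$ be continuous on $[0,T]\times\mathbb T^3$, with symmetric, uniformly positive principal symbol. Then $\partial_tw-B:\nabla^2w=g$ is uniquely solvable, and

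$$\|w\|_{\mathcal E_t}\le C\big(\|w(0)\|_{W^{5/3,6}}+\|g\|_{L^6((0,t)\times\mathbb T^3)}\big),\qquad t\le T. \tag{2.3}$$

Here $C$ depends only on an upper bound for $T$ and on the bounds and modulus of continuity of $B$. Bounded lower-order coefficients are allowed. We also use the transport estimate

$$\tfrac d{dt}\|\nabla\tilde\rho\|_6\le C\|\nabla b\|_\infty\|\nabla\tilde\rho\|_6+\|\rho\|_\infty\|\nabla\operatorname{div}b\|_6. \tag{2.4}$$

**Lemma 3.** *There is a unique maximal strong solution on $[0,T_*)$. Its lifetime $T_*$ is the increasing limit of the times at which $t+\|\tilde\rho\|_{W^{1,6}}+\|1/\rho\|_\infty+\|\tilde u\|_{W^{5/3,6}}$ first exceeds $j$, as $j\to\infty$.*

*Proof.* This is the classical iteration [25], applied for each fixed path $\psi$. Take $\hat u$ in a large ball of $\mathcal E_T$ with $\hat u(0)=u_0$. Solve the continuity equation with $b=Z\hat u$. For small $T$, (2.4) bounds $\tilde\rho$ in $C_tW^{1,6}$. Moreover $\tilde\rho$ is bounded below and has a modulus of continuity independent of the ball. Next solve

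$$\tilde\rho\,\partial_t\tilde u-\operatorname{div}(a\nabla\tilde u)=-\tilde\rho\, b\cdot\nabla\hat u-Z^{\mathsf T}\nabla\tilde p .$$

The right side is $O(T^{1/6})$ in $L^6_{t,x}$, so (2.3) shows that the ball is preserved for small $T$.

For two inputs, $\|\tilde\rho_1-\tilde\rho_2\|_{L^\infty L^2}\le CT^{1/2}\|\hat u_1-\hat u_2\|_{L^2H^1}$. The energy estimate for $\tilde u_1-\tilde u_2$ then gives a contraction in $L^\infty L^2\cap L^2H^1$. In that estimate, the term containing $\partial_t\tilde u_2$ is at most $\|\tilde\rho_1-\tilde\rho_2\|_2\|\partial_t\tilde u_2\|_3\|\tilde u_1-\tilde u_2\|_6$. The same estimate gives uniqueness.

The existence time depends only on the stated norms and on $\psi$ over a compact time interval. The construction is causal in $\psi$, so the solution is adapted. ∎

### The effective velocity

Let $R=\nu^{-1}\nabla\Delta^{-1}$, with $R1=0$, and put

$$z=Rp,\qquad v=u-z .$$

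Then $Lu-\nabla p=Lv$ and $F=\nu\operatorname{div}v$. Along particle paths,

$$\nu\frac d{dt}\log\rho(t,X_t)=\langle p\rangle-p(\rho(t,X_t))-F(t,X_t). \tag{2.5}$$

The operator $R$ maps $L^\infty$ boundedly into the log-Lipschitz functions. The Calderón–Zygmund inequality gives $\|\nabla Rg\|_q\le Cq\|g\|_\infty$ for $2\le q<\infty$.

**Lemma 4 (continuation).** *If $T_*<\infty$, then $\|\rho\|_\infty+\|1/\rho\|_\infty+\|v\|_{C^{1,1/4}}$ is unbounded on $[T_*/2,T_*)$.*

*Proof.* Suppose it is bounded. In this proof constants may depend on the path and the solution. The field $b$ is bounded and uniformly log-Lipschitz on $[T_*/2,T_*)$. Hence there is $\vartheta\in(0,1]$ such that any two trajectories satisfy $|Y_s-Y'_s|\le C|Y_t-Y_t'|^\vartheta$ for $s,t$ in that interval.

Let $\ell(t)$ be the difference of $\log\rho$ along the two trajectories. Since $p$ is increasing, (2.5) gives $\frac d{dt}|\ell|\le C|Y_t-Y'_t|^{1/4}$. As $\tilde\rho(T_*/2)$ is Hölder continuous, $\tilde\rho$ is uniformly Hölder in space. It is Lipschitz along trajectories, which have bounded speed, so it is also uniformly Hölder in time. Schauder's estimate for $R$ now bounds $\nabla z$, and hence $\nabla u$.

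We may therefore apply (2.3) on $[0,T_*]$ with $B=a/\tilde\rho$. Together with (2.4), this gives

$$\|\tilde u\|_{\mathcal E_t}^6\le C+C\int_0^t\|\nabla\tilde\rho\|_6^6\,ds,\qquad \|\nabla\tilde\rho(t)\|_6\le C+C\|\tilde u\|_{\mathcal E_t}\qquad(t<T_*).$$

By Gronwall's lemma both quantities stay bounded. This contradicts Lemma 3. ∎

### Reduction to zero momentum

Replace $(\rho,u)$ by $(\rho,u-\bar u)(t,x+\bar ut)$. This rotates each cosine–sine pair of Brownian motions through the deterministic angle $t\,k\cdot\bar u$. By Lévy's theorem the resulting processes are again independent Brownian motions. The old and new noise coordinates differ by the flow of $Z\bar u$, which preserves the solution class. Momentum is conserved, so in proving Theorem 1 we may assume

$$\langle\rho u\rangle=0,\qquad |u_0|\le 2M .$$

### The stopping time

Put

$$U=A^{1/2-3\delta},\qquad \tau=T_*\wedge\inf\Big\{t<T_*:\ \|u(t)\|_\infty\ge U\ \text{ or }\ \max(\|\rho(t)\|_\infty,\|1/\rho(t)\|_\infty)\ge 2M\Big\}.$$

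All estimates for the solution in Sections 3–6 are for $t<\tau$.

Let $e=\frac12\rho|u|^2$. Define $H$ by $H''(s)=p'(s)/s$ and $H(\bar\rho)=H'(\bar\rho)=0$. The energy $E=\int (e+H(\rho))$ is comparable to $\|u\|_2^2+\|\rho-\bar\rho\|_2^2$. By (2.1),

$$\frac{dE}{dt}=-\mu\|\nabla u\|_2^2-(\mu+\lambda)\|\operatorname{div}u\|_2^2,\qquad\text{so } E\lesssim1. \tag{2.6}$$

We write $d\Xi\preceq G\,dt$ if the inequality holds up to the differential of a continuous local martingale. If $\Xi\geq0$ and $d\Xi\preceq0$ on $[0,\tau)$, then localization and Fatou's lemma show that $\Xi_t1_{t<\tau}$ is a nonnegative supermartingale. In particular, it satisfies the maximal inequality.

### Short-time distortion of the noise flow

**Lemma 5.** *With probability at least $1-C/A$, for all $0\le s\le t\le s+1/A$,*

$$\|D(\psi_s\circ\psi_t^{-1})-I\|_\infty\le A^{\delta/4}(1+t)^{1/4}\big(A(t-s)\big)^{1/4}. \tag{2.7}$$

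*Proof.* Let $S_j$ be the supremum of $\|D(\psi_s\circ\psi_t^{-1})-I\|_\infty/(A(t-s))^{1/4}$ over $j/A\le s<t\le(j+2)/A$. By Brownian scaling and the flow property, its law is independent of $j$ and $A$.

For $A=1$, the $C^{1/4}([0,2];C^0)$ norm of $D\psi$ has all moments [21, §4.6 and Theorem 1.4.1]. We have

$$(D(\psi_s\circ\psi_t^{-1})-I)\circ\psi_t=(D\psi_s-D\psi_t)(D\psi_t)^{-1},$$

and $(D\psi_t)^{-1}$ is a polynomial in $D\psi_t$ because the determinant is one. Thus $S_j$ has all moments. By a union bound, $S_j\le(A(1+j))^{\delta/8}$ for all $j$, with probability at least $1-C/A$. Take $j=\lfloor As\rfloor$. ∎

Finally, polarizing (1.3) gives $\sum c_kk_ik_jk_lk_m=\delta_{ij}\delta_{lm}+\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}$. Hence

$$\sum_kc_k|k\times\xi|^2\,k\otimes k=\sum_kc_k(k\cdot\xi)^2(|k|^2I-k\otimes k)=4|\xi|^2I-2\,\xi\otimes\xi. \tag{2.8}$$

## 3. Mixing of the pressure and the momentum

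For $\beta\ge1$ let $\omega(\xi)=(\beta+|\xi|^2)^{-1}$, and put

$$\|g\|_-^2=\sum_{\xi\in\mathbb Z^3\setminus\{0\}}\omega(\xi)|\hat g(\xi)|^2 .$$

This is equivalent to $\|g-\langle g\rangle\|_{H^{-1}}^2$. Write $(\cdot,\cdot)_-$ for the associated bilinear form.

**Lemma 6.** *There are $\beta\geq1$ and $\gamma>0$ such that, for all $g\in H^1$,*

$$\sum_\alpha\Big[(g,T_\alpha^2g)_-+\|T_\alpha g\|_-^2\Big]\le-\gamma\|g\|_-^2 .$$

*Proof.* Fix $k,i$, and let $\partial=\sqrt{c_k}|k|\,e_{k,i}\cdot\nabla$. This operator commutes with functions of $k\cdot x$. The pair $T_c=\cos(k\cdot x)\partial$, $T_s=\sin(k\cdot x)\partial$ therefore satisfies

$$T_c^2+T_s^2=\partial^2,\qquad \|T_cg\|_-^2+\|T_sg\|_-^2=\tfrac12\|e^{ik\cdot x}\partial g\|_-^2+\tfrac12\|e^{-ik\cdot x}\partial g\|_-^2 .$$

So the sum in the lemma equals $\sum_{\xi\ne0}\mathcal G(\xi)|\hat g(\xi)|^2$, where

$$\mathcal G(\xi)=\tfrac12\sum_kc_k|k\times\xi|^2\big(\omega(\xi+k)+\omega(\xi-k)-2\omega(\xi)\big).$$

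We have $D^2\omega=-2\omega^2I+8\omega^3\xi\otimes\xi$. Uniformly in $\beta\ge1$, we also have $|D^4\omega(\xi+sk)|\le C\omega(\xi)^3$ for $|s|\le1$. Taylor's formula and (2.8) give

$$\mathcal G\le-10|\xi|^2\omega^2+8|\xi|^4\omega^3+C|\xi|^2\omega^3\le-(2-C/\beta)|\xi|^2\omega^2 .$$

Fix $\beta\ge C$. Then $\mathcal G\le-\omega/(\beta+1)$ for $|\xi|\ge1$. ∎

Let $g\in C_tH^1$ be adapted, with $\mathsf Dg\in L^2_tL^2$. The Itô–Wentzell formula, in the distributional form of [20], gives

$$dg=\Big(\mathsf Dg+\frac A2\sum T_\alpha^2g\Big)dt-\sqrt A\sum T_\alpha g\,dW^\alpha\quad\text{in }H^{-1}. \tag{3.1}$$

Itô's formula in $H^{-1}$, Lemma 6 and Young's inequality yield

$$d\|g\|_-^2\preceq\Big(-\frac{\gamma A}2\|g\|_-^2+\frac CA\|\mathsf Dg\|_-^2\Big)dt. \tag{3.2}$$

**Proposition 7.** *There are $C_1,c_1>0$ such that, with $t_1=C_1A^{-1}\log A$ and with probability at least $1-C/A$,*

$$\|u(t)\|_2+\|p(t)\|_-\le CA^{-40}e^{-5c_1t}\qquad(t_1\le t<\tau). \tag{3.3}$$

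*Proof.* For $f\in C^\infty(0,\infty)$ put $f^\sharp(s)=sf'(s)-f(s)$. Define finite families of functions by

$$\mathcal F_0=\{p\},\qquad \mathcal F_{j+1}=\{f^\sharp,\ pf^\sharp:\ f\in\mathcal F_j\}.$$

Let $n=82$, and put

$$\Pi_j=\sum_{f\in\mathcal F_j}\|f(\rho)\|_-^2\quad(0\le j\le n),\qquad \Theta=\|\rho u\|_-^2,\qquad V=\int\rho|v|^2,\qquad \mathcal D=\|\nabla v\|_2^2 .$$

Then $\|z\|_2^2\lesssim\Pi_0$ and $\|u\|_2^2\lesssim V+\Pi_0$. Also $\Pi_n\lesssim\|\rho-\bar\rho\|_2^2\lesssim E$.

*Step 1: functions of the density, and the momentum.* We have

$$\mathsf Df(\rho)=-\operatorname{div}(f(\rho)u)-f^\sharp(\rho)\Big(\operatorname{div}v+\frac{p-\langle p\rangle}\nu\Big).$$

For $f\in\mathcal F_j$ with $j<n$, it follows that

$$\|\mathsf Df(\rho)\|_-^2\lesssim \mathcal D+V+\Pi_0+\Pi_{j+1}. \tag{3.4}$$

Likewise, $\mathsf D(\rho u)=Lv-\operatorname{div}(\rho u\otimes u)$ gives $\|\mathsf D(\rho u)\|_-^2\lesssim \mathcal D+U^2(V+\Pi_0)$. By (3.2),

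$$d\Pi_j\preceq\Big[-\frac{\gamma A}2\Pi_j+\frac CA(\mathcal D+V+\Pi_0+\Pi_{j+1})\Big]dt, \tag{3.5}$$

$$d\Theta\preceq\Big[-\frac{\gamma A}2\Theta+\frac CA\big(\mathcal D+U^2(V+\Pi_0)\big)\Big]dt. \tag{3.6}$$

*Step 2: the effective velocity.* Apply $R$ to (3.1) with $g=p$, and compose with $\psi_t$ using the Itô–Wentzell formula. Since $T^2R-2TRT+RT^2=[T,[T,R]]$, we get

$$d\tilde z=\Big(R\,\mathsf Dp+\frac A2\sum[T_\alpha,[T_\alpha,R]]p\Big)^{\sim}dt+\sqrt A\sum\big([T_\alpha,R]p\big)^{\sim}dW^\alpha .$$

Both commutators are pseudodifferential operators of order $-1$ that annihilate constants. Applied to $p$, they have $L^2$ norm at most $C\Pi_0^{1/2}$.

We also have $\mathsf Du=\rho^{-1}Lv-u\cdot\nabla v-u\cdot\nabla z$. Apply Itô's formula to $V=\int\tilde\rho|\tilde u-\tilde z|^2$. The term containing $u\cdot\nabla v$ cancels the term containing $\mathsf D\rho$. What remains is

$$dV\preceq\Big[-2\mu \mathcal D-2\int\rho v\cdot(u\cdot\nabla z+R\,\mathsf Dp)+CA(V\Pi_0)^{1/2}+CA\Pi_0\Big]dt .$$

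Here

$$\Big|\int\rho v\cdot(u\cdot\nabla z)\Big|\lesssim\|v\|_6\|u\|_2\|\nabla z\|_3\lesssim(\mathcal D+V)^{1/2}(V+\Pi_0)^{1/2},$$

and $\|R\,\mathsf Dp\|_2$ is controlled by (3.4). Young's inequality gives

$$dV\preceq\Big[-\mu \mathcal D+\frac\gamma8A^{3/2}\Pi_0+C\big(A^{1/2}V+A\Pi_0+\Pi_1\big)\Big]dt. \tag{3.7}$$

Since $\rho u$ has mean zero,

$$V=\int\rho u\cdot v-\int\rho z\cdot v\lesssim(\Theta \mathcal D)^{1/2}+(V\Pi_0)^{1/2}.$$

Therefore

$$AV\lesssim \mathcal D+A^2\Theta+A\Pi_0. \tag{3.8}$$

*Step 3: fast decay.* Put

$$\Phi=V+\varepsilon A\Theta+\sum_{j=0}^{n-1}A^{1/2-j}\Pi_j ,$$

where $\varepsilon>0$ is fixed so that $\varepsilon C\le\mu/4$ for the constant in (3.6). Add (3.5)–(3.7) with these weights. For $j+1<n$, the source term $CA^{-1/2-j}\Pi_{j+1}$ is absorbed by the damping term $\frac\gamma2A^{1/2-j}\Pi_{j+1}$. Since $A^{1/2}\le U^2\le A$, for large $A$ we obtain

$$d\Phi\preceq\Big[-\frac\mu2\mathcal D-\frac{\gamma\varepsilon}2A^2\Theta-\frac\gamma4\sum_{j<n}A^{3/2-j}\Pi_j+CU^2V+CA^{1/2-n}\Pi_n\Big]dt .$$

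Because $U^2=o(A)$, inequality (3.8) absorbs $CU^2V$ and gives

$$d\Phi\preceq\big[-c(\mathcal D+A\Phi)+CA^{1/2-n}E\big]dt. \tag{3.9}$$

Now $\Phi(0)\lesssim A$ and $E\lesssim1$. Hence $\mathbb E[\Phi(t)1_{t<\tau}]\lesssim Ae^{-cAt}+A^{-1/2-n}$. Choose $C_1$ so large that this is $O(A^{1-n})$ at $t=t_1$.

*Step 4: decay for all time.* Since $p'>0$,

$$\|\rho-\bar\rho\|_2^2\lesssim\int(\rho-\bar\rho)(p-p(\bar\rho))=\int(\rho-\bar\rho)(p-\langle p\rangle).$$

As $p-\langle p\rangle=\nu\operatorname{div}(u-v)$, this gives $\|\rho-\bar\rho\|_2^2\lesssim\|\nabla u\|_2^2+\mathcal D$. Zero momentum and Poincaré's inequality give $\|u\|_2\lesssim\|\nabla u\|_2$. So (2.6) implies $E'\le-cE+C\mathcal D$.

Put $\Psi=\Phi+A^{1-n}E$. By (3.9), $d\Psi\preceq-c\Psi\,dt$ for large $A$. By Step 3, $\mathbb E[\Psi(t_1)1_{t_1<\tau}]\lesssim A^{-81}$. The maximal inequality now shows that, with probability at least $1-C/A$,

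$$\Psi(t)\le A^{-80}e^{-c(t-t_1)}\qquad(t_1\le t<\tau).$$

This implies (3.3). ∎

## 4. Kinetic energy does not concentrate

By (2.1), $\mathsf De=-\operatorname{div}(eu)+u\cdot Lu-u\cdot\nabla p$. Let $\phi$ be smooth and positive. Integrating by parts and using the boundedness of $p$,

$$\int\phi\,\mathsf De\le-\mu\int\phi|\nabla u|^2+C\int\Big(Ue|\nabla\phi|+|u||\nabla u||\nabla\phi|+\phi|\nabla u|+|u||\nabla\phi|\Big).$$

Young's inequality gives

$$\int\phi\,\mathsf De\le C_2\int e\Big(\frac{|\nabla\phi|^2}\phi+U^2\phi\Big)+C_2\int\phi. \tag{4.1}$$

Fix a smooth even function $\mathsf d$ on $\mathbb T^3$, positive away from $0$, with $\mathsf d(h)=|h|^2$ for $|h|\le1$.

**Proposition 8.** *With probability at least $1-CA^{-\delta}$, for all $t\le2t_1$ with $t<\tau$,*

$$\sup_y\int_{B(y,A^{-1/2})}|u(t)|^2\lesssim A^{-5/8+\delta}. \tag{4.2}$$

*Proof.* We may assume $C_2\ge1$. Put

$$\ell^2=\frac{13C_2}A,\qquad K=(\ell^2+\mathsf d)^{-5/4},\qquad J=\iint K(x-y)\,e(x)e(y)\,dx\,dy .$$

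Since $5/2<3$, we have $\int K\lesssim1$. Hence $J(0)\lesssim1$.

Our fields satisfy $\sigma_\alpha\cdot\nabla\sigma_\alpha=0$. Summing over cosine–sine pairs shows that the separation $\psi_t(x)-\psi_t(y)$ is a diffusion with generator $A\mathcal M$, where

$$\mathcal M=\sum_kc_k(1-\cos k\cdot h)(|k|^2I-k\otimes k):D_h^2 .$$

By (2.8), the coefficient matrix of $\mathcal M$ is $2|h|^2I-h\otimes h+O(|h|^4)$. For $|h|\le1$ put $s=\ell^2+|h|^2$. Then

$$D^2K=\frac52\,\frac Ks\Big(-I+\frac92\,\frac{h\otimes h}s\Big).$$

It follows that

$$\mathcal MK=\frac52\,\frac{K|h|^2}s\Big(-5+\frac92\frac{|h|^2}s+O(|h|^2)\Big),\qquad \frac{|\nabla K|^2}K\le\frac{25}{4\ell^2}\,\frac{K|h|^2}s .$$

So $\mathcal MK\le-K|h|^2/s$ in a fixed neighbourhood of $0$. By the choice of $\ell$, the quantity $A\mathcal MK+2C_2|\nabla K|^2/K$ is nonpositive there. Outside that neighbourhood it is at most $CA$.

Apply Itô's formula to $J=\iint K(\psi_t(x)-\psi_t(y))\tilde e(x)\tilde e(y)$. For each $y$, use (4.1) with $\phi=K(\cdot-y)$, and integrate against $e(y)\ge0$. Since $\int e\lesssim1$,

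$$dJ\preceq\Big[\iint\Big(A\mathcal MK+2C_2\frac{|\nabla K|^2}K\Big)(x-y)\,e(x)e(y)+CU^2J+C\Big]dt\le C(A+U^2J)\,dt .$$

Thus $\big(e^{-CU^2t}J+CA(2t_1-t)\big)1_{t<\tau}$ is a nonnegative supermartingale on $[0,2t_1]$. Its initial value is $O(\log A)$, and $U^2t_1\le1$. By the maximal inequality, $J\le A^{2\delta}$ on $[0,2t_1]\cap[0,\tau)$, except on an event of probability $O(A^{-2\delta}\log A)$.

Finally, $K(x-x')\gtrsim A^{5/4}$ when $x,x'$ lie in one ball of radius $A^{-1/2}$. This gives (4.2). ∎

Very short times need a simpler bound. Define the scales

$$r_*(t)=A^{-1/2-\delta}(1+t)^{-1},\qquad r_0(t)=\min\{\sqrt{t/2},\ r_*(t)\}.$$

**Lemma 9.** *Assume (2.7). If $0<t<\tau$ and $r:=\sqrt{t/2}\le r_*(t)$, then $\int_{B(y,2r)}|u(s)|^2\lesssim r^3$ for all $s\le t$ and all $y$.*

*Proof.* By (2.7), $\psi_s$ and $\psi_s^{-1}$ are $2$-Lipschitz for $s\le t$. Fix $y'$, and let $\phi_s=(r^2+\mathsf d(\psi_s^{-1}(\cdot)-y'))^{-2}$. Then $\mathsf D\phi_s=0$, $|\nabla\phi_s|\lesssim\phi_s/r$ and $\int\phi_s\lesssim r^{-1}$. Since $U\le1/r$, (4.1) gives

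$$\frac d{ds}\int\phi_se\lesssim r^{-2}\int\phi_se+r^{-1}.$$

The initial energy density is bounded, so $\int\phi_se\lesssim r^{-1}$ for $s\le2r^2=t$. On $B(\psi_s(y'),2r)$ we have $\phi_s\gtrsim r^{-4}$. As $y'$ is arbitrary, the lemma follows. ∎

## 5. A Schauder estimate with rough density

Let $Q_s=(-s^2,0)\times B_s$, and let $|g|_s=\big(|Q_s|^{-1}\int_{Q_s}|g|^2\big)^{1/2}$. Consider

$$\partial_t\rho+\operatorname{div}(\rho b)=0,\qquad \rho(\partial_t+b\cdot\nabla)w-\operatorname{div}(a\nabla w)=\operatorname{div}G+f\qquad\text{in }Q_1, \tag{5.1}$$

with $(2M)^{-1}\le\rho\le2M$. We assume that $\rho,w\in H^1(Q_1)$ and that $w,\nabla w$ are continuous on $\overline{Q_1}$. These assumptions are qualitative and do not enter the constants.

**Lemma 10.** *There are $\eta,C>0$, depending only on $M,\mu,\lambda$, with the following property. Suppose that $|b|\le\eta$ and $|a-a_0|\le\eta|t|^{1/4}$. Put*

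$$N=|w|_1+\|f\|_{L^\infty_tL^4_x}+\sup_t|t|^{-1/4}\|G(t)\|_{L^{12}(B_1)},\qquad P(x)=w(0,0)+\nabla w(0,0)x .$$

*Then $|w(0,0)|+|\nabla w(0,0)|\le CN$, and $|w-P|_s\le CNs^{5/4}$ for $0<s\le1$.*

*Proof. Step 1: the limit equation.* Suppose that $\rho_\infty=\rho_\infty(x)$ is measurable, with the same bounds as $\rho$. Let $w\in L^2_tH^1_x$ solve $\rho_\infty\partial_tw=Lw$ in $Q_{3/4}$.

Backward time mollifications of $w$, and their time derivatives, solve the same equation. Test with $\chi^2w$ and $\chi^2\partial_tw$, where $\chi$ is a cutoff vanishing near the parabolic boundary. This bounds $\nabla w$ and $\partial_tw$ in $L^2$ of a smaller cylinder by $C\|w\|_{L^2}$. Iterating bounds each $\partial_t^jw$ in $L^2_tH^1_x(Q_{2/3})$, and hence in $L^\infty_tL^6_x(Q_{2/3})$.

Interior elliptic regularity for $L$ then bounds $w$ and $\partial_tw$ in $L^\infty_tW^{2,6}_x(Q_{1/2})$. Since $W^{2,6}\subset C^{1,1/2}$, there is an affine function $P(x)$ with

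$$|P(0)|+|\nabla P|+\sup_{0<s\le1/2}s^{-3/2}|w-P|_s\le C\|w\|_{L^2(Q_{3/4})}. \tag{5.2}$$

*Step 2: improvement at one scale.* Let $C_0$ be the right side of (5.2) when $\|w\|_{L^2}=|Q_1|^{1/2}$. Fix $\theta\in(0,\frac12)$ with $C_0\theta^{3/2}\le\frac12\theta^{5/4}$. We claim that there is $\eta_0>0$ such that, whenever (5.1) holds with

$$|w|_1\le1,\qquad \|a-a_0\|_\infty+\|b\|_\infty+|f|_1+|G|_1\le\eta_0,$$

there is an affine $P(x)$ with $|P(0)|+|\nabla P|\le C_0$ and $|w-P|_\theta\le\theta^{5/4}$.

Suppose not, and take counterexamples $(\rho_j,w_j,a_j,b_j,f_j,G_j)$ with $\eta_0=1/j$. Test with $\chi^2w_j$ and use the continuity equation. This bounds $w_j$ in $L^2_tH^1_x(Q_{3/4})$. Pass to a subsequence with $w_j\rightharpoonup w$ in that space and $\rho_j\rightharpoonup\rho_\infty$ weakly-$*$ in $L^\infty$. We have

$$\partial_t\rho_j=-\operatorname{div}(\rho_jb_j),\qquad \partial_t(\rho_jw_j)=\operatorname{div}(a_j\nabla w_j+G_j-\rho_jw_j\otimes b_j)+f_j .$$

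Both right sides are bounded in $L^2_tH^{-1}_x(Q_{3/4})$, and the first tends to zero. So $\rho_\infty$ is independent of time. By the Aubin–Lions lemma, $\rho_j$ and $\rho_jw_j$ converge strongly in $L^2_tH^{-1}_x$ along a subsequence.

Pair these strong limits with the weak convergence of $w_j$. This first identifies the limit of $\rho_jw_j$ as $\rho_\infty w$. It then gives $\int\chi\rho_j|w_j|^2\to\int\chi\rho_\infty|w|^2$ for every spatial cutoff $\chi\in C_c^\infty(B_{3/4})$. Expanding the square, we get

$$\int_{Q_{3/4}}\chi\rho_j|w_j-w|^2\to0. \tag{5.3}$$

Thus $w_j\to w$ in $L^2(Q_{1/2})$, and $\rho_\infty\partial_tw=Lw$ in $Q_{3/4}$. The affine function from (5.2) then works for large $j$. This contradiction proves the claim.

*Step 3: iteration.* Multiply $w,f,G$ by a constant so that $N=\eta\le1$. Starting from $P_0=0$, we construct affine functions $P_j(x)$ such that

$$|w-P_j|_{\theta^j}\le\theta^{5j/4},\qquad |(P_{j+1}-P_j)(0)|+\theta^j|\nabla(P_{j+1}-P_j)|\le C_0\theta^{5j/4}.$$

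Suppose $P_0,\dots,P_j$ are constructed. Then $|\nabla P_j|\le C_0/(1-\theta^{1/4})$. Put $s=\theta^j$. The function $s^{-5/4}(w-P_j)(s^2t,sx)$ solves (5.1) with density $\rho$, tensor $a$, drift $sb$, and sources

$$s^{-1/4}\big(G+(a-a_0)\nabla P_j\big),\qquad s^{3/4}\big(f-\rho\, b\cdot\nabla P_j\big),$$

all evaluated at $(s^2t,sx)$.

Hölder's inequality gives $|G|_s\le C\eta s^{1/2-1/4}$ and $|f|_s\le C\eta s^{-3/4}$. So both rescaled sources are $O(\eta)$ in $L^2(Q_1)$, uniformly in $j$. For small $\eta$, Step 2 applies and produces $P_{j+1}$.

The $P_j$ converge to an affine function $P_\infty$ with bounded coefficients and $|w-P_\infty|_s\le Cs^{5/4}$. Continuity of $w$ gives $P_\infty(0)=w(0,0)$. Continuity of $\nabla w$ gives $w(t,x)=w(t,0)+\nabla w(0,0)x+o(s)$ on $Q_s$. Taking the part that is odd in $x$ shows that $\nabla P_\infty=\nabla w(0,0)$. ∎

We now apply this to the fluid. Write $[\,\cdot\,]_{1/4}$ for the spatial Hölder seminorm.

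**Proposition 11.** *Assume (2.7). Let $0<t<\tau$, $0<r\le r_0(t)$ and $I_r=[t-r^2,t]$. Then*

$$\frac{\|v(t)\|_\infty}r+\|\nabla v(t)\|_\infty+r^{1/4}[\nabla v(t)]_{1/4}\lesssim\frac{\mathcal N}r+\Big(\frac r{r_*(t)}\Big)^{1/4}+r^{1/4}\Big(U+\sup_{I_r}\|\nabla v\|_\infty\Big), \tag{5.4}$$

*where $\mathcal N$ may be either of*

$$\mathcal N_{\rm loc}=1+\sup_{s\in I_r,\ y}\Big(r^{-3}\int_{B(y,2r)}|u(s)|^2\Big)^{1/2},\qquad \mathcal N_{\rm glob}=r^{-3/2}\sup_{I_r}\big(\|u\|_2+\|p\|_-\big).$$

*Proof.* The argument is pathwise. For $s\in I_r$ we use the coordinates $\varphi_s=\psi_s\circ\psi_t^{-1}$, so that $\varphi_t$ is the identity. In this proof, tildes and the quantities $Z,a,b$ refer to $\varphi_s$. Equations (2.2) still hold, because $\varphi_s$ and $\psi_s$ differ by a fixed volume-preserving map. By (2.7),

$$|Z-I|+|a-a_0|\lesssim\kappa\Big(\frac{t-s}{r^2}\Big)^{1/4},\qquad \kappa=A^{-\delta/4}(1+t)^{-1/4}\Big(\frac r{r_*(t)}\Big)^{1/2}. \tag{5.5}$$

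In particular, $\varphi_s^{\pm1}$ are $2$-Lipschitz and $|b|\le2U$.

Put $\zeta=R\tilde p$ and $w=\tilde u-\zeta$. Here $R$ is the constant-coefficient operator in the new coordinates, so $\zeta$ is weakly differentiable in time. At the final time, $w(t)=v(t)$. Since $L\zeta=\nabla\tilde p$, the pair $(\tilde\rho,w)$ satisfies the equations (5.1) with

$$G=(a-a_0)\nabla\zeta-\tilde p\,(Z^{\mathsf T}-I),\qquad f=-\tilde\rho\,(\partial_s+b\cdot\nabla)\zeta .$$

We have $\partial_s\zeta=-R\big(\operatorname{div}(\tilde pb)+p^\sharp(\tilde\rho)\operatorname{div}b\big)$ and $\|\operatorname{div}b\|_\infty=\|\operatorname{div}u\|_\infty\lesssim1+\|\nabla v\|_\infty$. Hence

$$\|f(s)\|_4\lesssim U+\|\nabla v(s)\|_\infty. \tag{5.6}$$

Using $\|\nabla\zeta\|_q\lesssim q$ with $q=12+\log(1/r)$, we also get

$$\Big(r^{-3}\int_{B(y,r)}|\nabla\zeta|^{12}\Big)^{1/12}\lesssim\log(1/r). \tag{5.7}$$

Fix $y$, and apply Lemma 10 to $r^{-1}w(t+r^2\,\cdot\,,y+r\,\cdot\,)$. The rescaled drift is at most $2rU\le2A^{-4\delta}$. Together with (5.5), this verifies the hypotheses for large $A$. The rescaled sources are $rf$ and $G$. We bound the three parts of $N$.

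* By (5.6), the part coming from $f$ is at most $Cr^{1/4}(U+\sup_{I_r}\|\nabla v\|_\infty)$.
* By (5.5) and (5.7), the part coming from $G$ is at most $C\kappa\log(1/r)$. This is $O((r/r_*(t))^{1/4})$, because $A^{-\delta/4}(1+t)^{-1/4}\log(1/r_*(t))\lesssim1$.
* The part coming from $w$ is at most $C\mathcal N/r$. For $\mathcal N_{\rm loc}$, use $|\zeta|\lesssim1$ and $\varphi_s(B(y,r))\subset B(\varphi_s(y),2r)$. For $\mathcal N_{\rm glob}$, use $\|\zeta\|_2\lesssim\|\tilde p\|_-\lesssim\|p\|_-$. The last inequality follows by duality, since $\varphi_s$ preserves volume and has a $2$-Lipschitz inverse.

This bounds $v(t,y)$ and $\nabla v(t,y)$ as claimed. For the Hölder seminorm, let $|y-y'|=hr$ with $0<h\le\frac12$. Compare the two affine approximations on the rescaled cylinder of radius $h$ about $y'$, which lies in the cylinder of radius $2h$ about $y$. Their gradients differ by at most $Ch^{1/4}$ times the right side of (5.4). For larger distances, use the bound on $\nabla v$. ∎

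## 6. Proof of Theorem 1

Work on the event where (2.7), (3.3) and (4.2) all hold. It has probability at least $1-CA^{-\delta}$.

*Step 1: a rough gradient bound.* Fix $T<\tau$, and let $S=\sup_{0<t\le T}r_0(t)\|\nabla v(t)\|_\infty$. This is finite for a strong solution. Apply (5.4) with $r=r_0(t)$ and $\mathcal N_{\rm loc}\lesssim U$. For $s\in I_r\subset[t/2,t]$ we have $r_0(s)\ge r_0(t)/\sqrt2$. Hence $S\le CU+CA^{-1/8}S$, and so $S\lesssim U$. Using (5.4) once more,

$$\|\nabla v(t)\|_\infty+r_0(t)^{1/4}[\nabla v(t)]_{1/4}\lesssim U/r_0(t)\qquad(0<t<\tau). \tag{6.1}$$

In particular,

$$\int_0^{2t_1\wedge\tau}\|F\|_\infty\,dt\lesssim U\big(t_1^{1/2}+t_1A^{1/2+\delta}\big)\lesssim A^{-2\delta}\log A. \tag{6.2}$$

*Step 2: the velocity in the initial layer.* Let $0<t\le2t_1$, $t<\tau$, and $r=r_0(t)$. If $r=\sqrt{t/2}$, Lemma 9 gives $\mathcal N_{\rm loc}\lesssim1$. If $r=r_*(t)$, then $2r\le A^{-1/2}$, and (4.2) gives

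$$\mathcal N_{\rm loc}^2\lesssim A^{3/2+3\delta}A^{-5/8+\delta}=A^{7/8+4\delta}.$$

By (5.4), (6.1) and $|z|\lesssim1$,

$$\|u(t)\|_\infty\le C\big(A^{7/16+2\delta}+A^{-1/8}U\big)\le U/2. \tag{6.3}$$

The last inequality holds for large $A$, because $\frac7{16}+2\delta=0.4575<0.47=\frac12-3\delta$.

*Step 3: later times.* Let $2t_1\le t<\tau$, and take $r=A^{-8}e^{-c_1t}$. For large $A$ we have $r\le r_0(t)=r_*(t)$ and $I_r\subset[t_1,t]$. By (3.3), $\mathcal N_{\rm glob}\lesssim r^{7/2}$. By (6.1), $U+\sup_{I_r}\|\nabla v\|_\infty\lesssim A(1+t)$. So (5.4) gives

$$\|v(t)\|_\infty+\|\nabla v(t)\|_\infty\lesssim r^{5/2}+r^{1/4}A(1+t)\lesssim A^{-1}e^{-ct}. \tag{6.4}$$

The Gagliardo–Nirenberg inequality and (3.3) give $\|z\|_\infty\lesssim\|z\|_2^{1/4}\|\nabla z\|_6^{3/4}\lesssim A^{-10}e^{-ct}$. Hence

$$\|u(t)\|_\infty\lesssim A^{-1}e^{-ct}. \tag{6.5}$$

*Step 4: the density.* By (6.2) and (6.4),

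$$\int_0^\tau\|F\|_\infty\,dt\lesssim A^{-\delta}.$$

At a maximum point of $\rho(t)$ we have $p\ge\langle p\rangle$. So (2.5) gives $\nu\frac d{dt}\log\max\rho\le\|F\|_\infty$ for almost every $t$. Similarly, $\nu\frac d{dt}\log\min\rho\ge-\|F\|_\infty$. Therefore

$$e^{-CA^{-\delta}}\min\rho_0\le\rho\le e^{CA^{-\delta}}\max\rho_0\qquad\text{on }[0,\tau). \tag{6.6}$$

*Step 5: conclusion.* For large $A$, the bounds (6.3), (6.5) and (6.6) keep the solution strictly away from the thresholds that define $\tau$. By continuity, $\tau=T_*$. If $T_*$ were finite, (6.1) and the bounds on $u$ and $\rho$ would contradict Lemma 4. Thus $T_*=\infty$.

It remains to prove that $\rho$ converges. Let $\ell(t)$ be the difference of $\log\rho$ along two particle paths. Since $p'>0$, (2.5) gives

$$\tfrac d{dt}|\ell|\le-c|\ell|+2\nu^{-1}\|F\|_\infty .$$

By (6.2) and (6.4), $|\ell(t)|\lesssim e^{-c't}$, uniformly in the pair of paths. Since $\langle\rho(t)\rangle=\bar\rho$, assertion 1 follows. ∎

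## 7. Proof of Theorem 2

Mollify the data. The mollified data $(\rho_0^j,u_0^j)$ satisfy (1.4). Let $\mathcal A_j$ be the event used in Section 6 for these data, with the same original Brownian motions for every $j$. The event $\limsup_j\mathcal A_j$ has probability at least $1-CA^{-\delta}$. Fix a path in it, and a subsequence along which the path belongs to $\mathcal A_j$. Undoing the Galilean shifts does not affect (6.1), and $u^j$ remains bounded by $U+M$. We argue on an arbitrary finite time interval and then take a diagonal subsequence.

*The flows.* By (6.1), the fields $b^j$ are uniformly bounded, with log-Lipschitz norms $O(t^{-1/2})$ uniformly in $j$. Their flows $Y^j_t$ and the inverse flows are therefore equicontinuous. Along a subsequence they converge uniformly to mutually inverse homeomorphisms $Y_t$ and $Y_t^{-1}$. Put $X^j_t=\psi_t\circ Y^j_t$ and $X_t=\psi_t\circ Y_t$.

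*The densities.* Again by (6.1), the functions

$$\mathcal I^j(t,y)=\int_0^t\big(\langle p(\rho^j)\rangle-F^j(s,X^j_s(y))\big)\,ds$$

are equicontinuous: use the integrable sup bound near $s=0$ and the Hölder bound afterwards. Let $\mathcal I$ be a uniform limit. By (2.5), $\varrho^j=\rho^j\circ X^j$ satisfies

$$\nu\log\varrho^j(t,y)=\nu\log\rho_0^j(y)-\int_0^tp(\varrho^j(s,y))\,ds+\mathcal I^j(t,y). \tag{7.1}$$

By Gronwall's lemma, $\varrho^j(\cdot,y)$ converges uniformly whenever $\rho^j_0(y)\to\rho_0(y)$. This holds almost everywhere, and at every continuity point of $\rho_0$. The limit $\varrho$ solves (7.1) with $\rho_0$ and $\mathcal I$.

The Jacobian of $Y^j_t$ is $\rho_0^j/\varrho^j$, which is uniformly bounded above and below. So $Y^j_t$, $Y_t$ and their inverses distort Lebesgue measure by a bounded factor. Approximating $\varrho$ in $L^2$ by continuous functions, we conclude that $\tilde\rho^j\to\tilde\rho:=\varrho\circ Y^{-1}$ strongly in $L^2_{t,x}$.

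*The velocities.* By (2.6), $\tilde u^j$ is bounded in $L^2_tH^1_x$. By (2.2), $\partial_t(\tilde\rho^j\tilde u^j)$ is bounded in $L^2_tH^{-1}_x$. The argument leading to (5.3) gives $\tilde u^j\to\tilde u$ strongly in $L^2_{t,x}$ along a subsequence. We can now pass to the limit in the weak form of (2.2), including the initial data, and in assertions 1 and 2. Interpolation with the log-Lipschitz bound gives $b^j\to b$ in $L^1_tC_x$. Hence $\dot Y=b(t,Y)$, which is the pathwise form of (1.2).

*The interface.* Since $X_t$ is a homeomorphism, $\Gamma_t$ is embedded. Since $\mathcal I$ is continuous, the limit of (7.1) shows that $\varrho(t,\cdot)$ is continuous up to $\Gamma_0$ on each side. At $y\in\Gamma_0$, the two traces $\varrho_\pm$ solve that equation with the same $\mathcal I(\cdot,y)$. Therefore

$$\nu\frac d{dt}(\log\varrho_+-\log\varrho_-)=-\big(p(\varrho_+)-p(\varrho_-)\big).$$

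On $[(2M)^{-1},2M]$ we have $c\le sp'(s)\le C$. The two-sided bound on the jump follows. ∎
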